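\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\sD}{\mathsf D}
\newcommand{\bM}{\mathbf M}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Global EPK Flows with Vorticity]{Global Existence of Axisymmetric Flows with Vorticity for the Quantum Euler--Poisson--Korteweg System}
\author{Claude}
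\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Euler--Poisson--Korteweg and Euler--Korteweg systems with quantum capillarity. We prove that smooth axisymmetric swirl-free perturbations of a constant equilibrium, with small energy and compactly supported vorticity of one sign, stay smooth and away from vacuum for all time. The global theorems of Audiard--Haspot, Song, and Cui--Shi require irrotational data. With vorticity, the known lifespan was inversely proportional to the size of the solenoidal velocity. We also show that an axisymmetric swirl-free solution of any size, with vorticity of any sign, can break down only if its density approaches zero or infinity. The proofs use no time decay of the solution. The main ingredient is a parametrix for a high-frequency wave that crosses a rough vortex.
\end{abstract}

\maketitle

\section{Introduction}
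\subsection{Setting and Reformulation}
We study the Euler--Poisson--Korteweg (EPK) system on $\R^3$ with quantum capillarity,
\begin{equation}\label{epk}
\begin{aligned}
\rho_t+\dive(\rho u)&=0,\\
u_t+u\cdot\nabla u+\nabla f(\rho)&=\nu\nabla\phi+\nabla K(\rho),\qquad K(\rho)=\frac{\Delta\sqrt\rho}{2\sqrt\rho},\\
\Delta\phi&=\rho-1.
\end{aligned}
\end{equation}
The enthalpy $f$ is given by $f'(\rho)=p'(\rho)/\rho$ and $f(1)=0$, where the pressure $p$ is smooth on $(0,\infty)$ and $c:=p'(1)>0$. The constant $\nu\ge0$ is fixed. For $\nu=0$ the potential $\phi$ is omitted, and \eqref{epk} is the Euler--Korteweg system. The term $K$ corresponds to the capillarity coefficient $1/(4\rho)$, to which any positive multiple of $1/\rho$ reduces by scaling.

Put $r=(x_1^2+x_2^2)^{1/2}$ and $x^\perp=(-x_2,x_1,0)$. A flow is axisymmetric without swirl if it is invariant under rotations about the $x_3$-axis and $u\cdot x^\perp=0$. Its vorticity then has the form
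\[
\omega=\curl u=\rho\,q\,x^\perp .
\]
We call such a solution \emph{regular} if $\rho>0$, if $q(t)\in C_c^\infty(\R^3)$, and if $\rho-1$, $u$, $\nu\nabla\phi$ are continuous in time with values in every $H^k$. Regular data are defined in the same way.

Write $u=A+\nabla\theta$, with $A=\curl(-\Delta)^{-1}\omega$ and $\theta\in L^6$, and set
\[
\psi=\sqrt\rho\,e^{i\theta},\qquad \cL=i\partial_t+\tfrac12\Delta+iA\cdot\nabla .
\]
Since $u\cdot\nabla u=\frac12\nabla|u|^2-u\times\omega$, the momentum equation splits into
\[
A_t=\mathbb P(u\times\omega),\qquad \theta_t+\tfrac12|u|^2+\Pi+f(\rho)=\nu\phi+K,\qquad \Pi:=-\Delta^{-1}\dive(u\times\omega),
\]
where $\mathbb P$ is the Leray projection. Together with the continuity equation, this gives
\begin{equation}\label{sch}
\cL\psi=V\psi,\qquad q_t+u\cdot\nabla q=0,\qquad V:=f(\rho)-\nu\phi+\Pi+\tfrac12|A|^2 .
\end{equation}
This version of the Madelung transform, in which vorticity acts as a magnetic field, is known in the physics literature; see \cite{FT}.

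\subsection{Main Results}
Fix $\delta=10^{-6}$. The exponents in this paper are not optimized.

\begin{mainthm}\label{thm1}
For every $M_0\ge1$ there are $\bar\eps,C>0$, depending only on $M_0$, $p$ and $\nu$, with the following property. Let $(\rho_0,u_0)$ be regular data such that $q_0$ does not change sign and
\begin{gather*}
\|\rho_0-1\|_{H^2}+\|u_0\|_{H^1}+\|q_0\|_\infty+\|\jb r^2q_0\|_1\le M_0,\\
\|\rho_0-1\|_{H^1}+\|u_0\|_2+\nu\|\nabla\phi_0\|_2=\eps\le\bar\eps .
\end{gather*}
Then \eqref{epk} has a unique regular solution on $[0,\infty)$ with these data. For all $t\ge0$,
\[
\|\rho(t)-1\|_\infty\le C\eps^{\delta/2},\qquad \|\rho(t)-1\|_{H^1}+\|u(t)\|_2\le C\eps,\qquad \|\omega(t)\|_1+\|\omega(t)\|_2\le C .
\]
\end{mainthm}

The second theorem has no smallness or sign assumption.

\begin{mainthm}\label{thm2}
Let $(\rho,u)$ be a regular solution on $[0,T_*)$, with $T_*<\infty$. If $\rho$ and $1/\rho$ are bounded on $[0,T_*)\times\R^3$, then the solution extends as a regular solution beyond $T_*$.
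\end{mainthm}

\begin{remark}
\begin{enumerate}
\item Theorem~\ref{thm1} covers coaxial vortex rings of the same orientation, together with sound waves. Only the energy has to be small, so thin rings with large $\|\omega_0\|_\infty$ are allowed. No weighted norm of $\rho_0-1$ or $\nabla\theta_0$ is needed, and neither is neutrality.
\item The distribution of $q$ with respect to $\rho\,dx$ is conserved, so the vortex persists for all time. We make no claim about scattering or about uniform bounds for high Sobolev norms.
\item The sign of $q_0$ is used only to bound $\int r^2|q|\,dx$. The corresponding problems for general capillarity and for planar flows are not settled here. In the plane, the time integral in Section~\ref{sec:far} diverges logarithmically.
\end{enumerate}
\end{remark}

\subsection{Previous Results}
Benzoni-Gavage, Danchin and Descombes \cite{BDD} proved local well-posedness for the Euler--Korteweg system. Their continuation criterion requires $L^1_tL^\infty_x$ bounds on $\Delta\rho$ and on first derivatives of $u$. Global weak solutions of quantum hydrodynamics were obtained from wave functions by Antonelli and Marcati \cite{AM}. Smooth solutions can develop vacuum in finite time \cite{Au}.

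The global theory of smooth solutions near equilibrium has been developed for irrotational data. It goes back to Guo \cite{Guo} for the Euler--Poisson system. Audiard and Haspot \cite{AH} treated the Euler--Korteweg system in dimensions $d\ge3$, and Song \cite{Song} treated the three-dimensional EPK system. Cui and Shi \cite{CS}, whose paper is our starting point, treated two-dimensional EPK systems of quantum hydrodynamic type. These works allow more general capillarities than \eqref{epk}. Their proofs depend on the time decay of the whole solution.

For rotational data, Audiard \cite{Au} and Sun \cite{Sun} showed that small Euler--Korteweg solutions exist for a time at least of order $\|\mathbb Pu_0\|^{-1}$. Ionescu and Lie \cite{IL} had obtained a bound of this type for the Euler--Maxwell system. This is the time scale on which the vorticity begins to move. We know of no earlier global theorem for the Cauchy problem for \eqref{epk} with distributed vorticity. A different class of global rotational flows, for planar rotation-invariant Chaplygin gases, was found by Hou and Yin \cite{HY}.

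For incompressible axisymmetric flows without swirl, global regularity is due to Ukhovskii and Yudovich \cite{UY}. Theorem~\ref{thm1} is a compressible counterpart at small energy. The use of the impulse to bound the velocity of a vortex of one sign follows Feng and \v Sver\'ak \cite{FS}.

\subsection{New Ingredients}
A vortex emits and scatters sound forever, and we have no uniform bound on any derivative of $q$. For $\psi$, the conservation laws give only $\nabla\psi\in L^2$. This is half a derivative short of controlling $\rho$ pointwise.

The first ingredient recovers this half derivative uniformly in time. We test the frequency $N$ part of $\psi$ against a spherical wave that converges to the point of observation, with a phase that compensates for the vortex. Phase corrections for magnetic potentials appear in \cite{RT,Stef}. Here a real phase, estimated with $\omega\in L^2$ alone, leaves an error of order one on every dyadic time scale. We therefore split $A$ at the frequency $N^{1/3}$. Below it we use a damped real phase. Above it we use a complex phase that accounts for diffraction, as in the Rytov approximation of optics. Axisymmetry gives a bound for the vorticity met by a fast ray, and this bound controls both phases. A single critical scale remains, at distance $N^{1/3}$ from the observation point. Different frequencies thus see different parts of the vortex, and the errors can be summed in $N$.

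The second ingredient propagates smoothness without a Lipschitz bound on $u$. The vortex varies slowly compared with the time frequency $N^2$ of $\psi_N$. Time differences of high order therefore remove most of its forcing, and a weighted smoothing estimate absorbs the rest.

\subsection{Sketch of the Proof}
While $\rho$ stays close to $1$, the energy and the impulse give the bounds \eqref{H} below. From these bounds and the initial data we derive
\[
|\psi_N(t,x)|\ls\mu_N\|\nabla\psi_N(t)\|_2+N^{-\delta/2},\qquad \sum_N\mu_N^2\ls1 .
\]
The parametrix handles the last $N^\delta$ units of time. Earlier times are handled by writing \eqref{epk} as a linear dispersive equation for $\rho$ with a stress in $L^1$, following Lighthill \cite{Li}. Summation in $N$ closes the bootstrap for $\rho$. Theorem~\ref{thm2} then yields global smoothness.

\subsection{Organization}
Section~\ref{sec:pre} collects the conservation laws and the geometric estimates. Section~\ref{sec:point} proves the pointwise bound and reduces Theorem~\ref{thm1} to Theorem~\ref{thm2}. Section~\ref{sec:reg}, which is independent of Section~\ref{sec:point}, proves Theorem~\ref{thm2}.

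\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
We write $y\wedge y'=\min\{y,y'\}$ and $[y]=\max\{y,1/y\}$. The frequencies $N,\lambda$ are dyadic. The operator $P_\lambda$ is a radial Littlewood--Paley projection to $\lambda/2\le|\xi|\le2\lambda$, and $g_\lambda=P_\lambda g$. The meaning of $g_{\le\lambda}$ and $g_{>\lambda}$ is the usual one, and $\widetilde P_N$ is a wider projection to $|\xi|\simeq N$. We write $O_Y(\alpha)$ for a function whose norm in $Y$ is $\ls\alpha$. The Hardy--Littlewood maximal operator is $\bM$, and
\[
\Phi_\lambda(x)=\lambda^3\jb{\lambda x}^{-5}.
\]

A circle meets a ball of radius $d$ in length $O(d)$. Hence, for axisymmetric $g\ge0$,
\begin{equation}\label{ball}
\int_{B(x,d)}rg\ls d\int g,\qquad \Phi_\lambda*(rg)\ls\lambda^2\|g\|_1 .
\end{equation}
If $|g|$ is axisymmetric and $g$ has frequency $\ls\lambda$, then $r|g|^2\ls\Phi_\lambda*((r+\lambda^{-1})|g|^2)$. Therefore
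\begin{equation}\label{bern}
\|r^{1/2}g\|_\infty\ls\lambda\|g\|_2 .
\end{equation}

\subsection{Local Existence and Conservation Laws}\label{sec:local}
Consider \eqref{sch} and $\phi_t=-\Delta^{-1}\dive(\rho u)$ as a system for axisymmetric $(\psi,\phi,q)$, where
\[
\rho=|\psi|^2,\qquad A=\curl(-\Delta)^{-1}(\rho qx^\perp),\qquad u=A+\im(\nabla\psi/\psi).
\]
It is equivalent to \eqref{epk}, because $\curl(u\times\omega)=-\dive(\rho qu)x^\perp$. Take $\psi-1,\phi\in L^6$ and $\nabla\psi,\nabla\phi,q\in H^k$. Suppose that $|\psi|$ is bounded below and that a fixed ball $B$ contains the unit neighborhood of the support of $q$. For $k\ge2$, the quantities $\nabla A,u,\nabla V\in H^k$ are then locally Lipschitz functions of the unknowns, so no derivative is lost. The standard iteration for transport equations is bounded at level $k=3$ and contracts at level $k=2$. It gives a unique local solution.

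For $\mathcal E_k=1+\|(\nabla\psi,\nu\nabla\phi,q)\|_{H^k}^2$, the Moser and commutator inequalities give
\begin{equation}\label{tame}
\frac{d}{dt}\mathcal E_k\le C\big(1+\|\nabla u\|_{L^\infty(B)}\big)\mathcal E_k .
\end{equation}
Here $C$ depends on $k$, on $B$, and on the $L^\infty$ norms of $\psi^{\pm1},\nabla\psi,V,A,\nabla A,q,\nabla q$. In particular, regular data generate a unique maximal regular solution.

Let $F'=f$ and $F(1)=0$. The quantities $\|q\|_\infty$, $\int\rho|q|$ and
\[
\mathcal E=\int\Big(\tfrac12\rho|u|^2+\tfrac12|\nabla\sqrt\rho|^2+F(\rho)+\tfrac\nu2|\nabla\phi|^2\Big)dx
\]
are conserved. So is the impulse
\begin{equation}\label{impulse}
\frac12\int r^2\rho q\,dx+\int(\rho-1)u_3\,dx .
\end{equation}
Indeed, the first term has derivative $\int(u\times\omega)_3=-\int u\cdot\nabla u_3$. The second has derivative $\int u\cdot\nabla u_3$, since $\int(\rho-1)\nabla(f-\nu\phi-K)=0$.

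In the rest of the paper we work under the hypothesis
\begin{equation}\label{H}\tag{H}
\|\rho^{\pm1}\|_\infty+\|\rho-1\|_{H^1}+\|u\|_2+\nu\|\nabla\phi\|_2+\|q\|_\infty+\|\jb r^2q\|_1\ls1 .
\end{equation}
It implies $|\omega|\ls r$ and $\|\nabla\psi\|_2+\|\omega\|_1+\|A\|_{H^1}+\nu\|\phi\|_\infty\ls1$.

\subsection{Bounds for the Potentials}
\begin{lemma}\label{lem:pot}
For all $\lambda$ and $0\le j\le2$,
\begin{gather*}
|\nabla^jA_\lambda|\ls\lambda^{j-1}\Phi_\lambda*|\omega|,\qquad \|A_\lambda\|_\infty\ls\lambda^2\wedge\lambda^{-1/3},\\
\|\partial_tA_\lambda\|_2+\lambda\|\Pi_\lambda\|_2\ls\lambda^{3/2}\wedge\lambda^{2/3},\qquad \|\Pi_\lambda\|_1\ls\lambda^{-1},\qquad |\Pi_\lambda|^2\ls\Phi_\lambda*(rq^2).
\end{gather*}
In particular $\|A\|_\infty+\|\Pi\|_2\ls1$. For $\lambda\ge1$ we also have $\|\jb r^{-1}\Pi_\lambda\|_2\ls\lambda^{-1}$.
\end{lemma}

\begin{proof}
The first bound is the Biot--Savart law. By \eqref{ball}, $\Phi_\lambda*|\omega|^3\ls\lambda^2$, and hence $\Phi_\lambda*|\omega|^2\ls\lambda^{4/3}$. Together with $\|\omega\|_1\ls1$, this gives the bound for $\|A_\lambda\|_\infty$. Next,
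\[
|\partial_tA_\lambda|+\lambda|\Pi_\lambda|\ls\Phi_\lambda*(|u||\omega|).
\]
The right side is $O_{L^1}(1)$ and $O_{L^2}(\lambda^{3/2})$. Its square is bounded both by $(\Phi_\lambda*|u|^2)(\Phi_\lambda*|\omega|^2)$ and by $(\Phi_\lambda*(r|u|^2))(\Phi_\lambda*(|\omega|^2/r))$. This and \eqref{ball} prove the second line. The last assertion follows from $|\omega|\ls r$.
\end{proof}

\subsection{Integrals along Fast Rays}
\begin{lemma}\label{lem:tube}
Let $\Sigma$ be a straight tube of radius $d\le1$ and length $\ell$. Then
\[
\int_\Sigma|\omega|^2\ls d^{1/2},\qquad \int_\Sigma|\omega|\ls d\,(1\wedge\ell d)^{1/2}+d^{8/7}.
\]
\end{lemma}

\begin{proof}
After a rotation about the axis, $\Sigma\subset\{|x_1-r_0|\le d\}$ for some $r_0\ge0$. A horizontal circle of radius $r$ about the axis therefore meets $\Sigma$ in length $\ls(rd)^{1/2}$. Thus $\int_\Sigma|\omega|^2\ls d^{1/2}\int r^{-1/2}|\omega|^2\ls d^{1/2}$.

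Let $\Sigma'=\emptyset$ if $\Sigma$ makes an angle at most $\pi/4$ with the vertical. Otherwise let $\Sigma'=\Sigma\cap\{r\le2(r_0+d)\}$. Each circle meets $\Sigma\setminus\Sigma'$ in length $\ls d$. Hence
\[
\int_{\Sigma\setminus\Sigma'}|\omega|^j\ls d\int|\omega|^j/r\ls d,\qquad j=1,2.
\]
Since $|\Sigma|\ls\ell d^2$, it follows that $\int_{\Sigma\setminus\Sigma'}|\omega|\ls d(1\wedge\ell d)^{1/2}$.

The volume of $\Sigma'$ is $\ls d^2(r_0+d)$. If $r_0\le2d^{-3/7}$, then $\int_{\Sigma'}|\omega|\ls d^2(r_0+d)^2\ls d^{8/7}$. Otherwise $r\ge r_0/2$ on $\Sigma'$, and $\int_{\Sigma'}|\omega|\ls d^{1/2}r_0^{-3/2}\int r|\omega|\ls d^{8/7}$.
\end{proof}

\begin{lemma}\label{lem:ray}
Let $N\ge1$, $|v|\simeq N$ and $y\in\R^3$. Let $I$ be a time interval with $|I|\le\lambda^{-2}\wedge N^{1/21}$. Then
\[
\frac N\lambda\int_I(\Phi_\lambda*|\omega|)(s,y+sv)\,ds\ls\Big(\frac{N^{1/3}}\lambda\Big)^{1/7}.
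\]
\end{lemma}

\begin{proof}
Put $d=1/\lambda$ and $I=[s_1,s_2]$. Since $y$ is arbitrary, we may replace $\Phi_\lambda$ by $\zeta_d=d^{-3}\zeta(\cdot/d)$, where $\zeta\ge0$ is smooth and supported in the unit ball. Set
\[
g(s,x)=Nd\int_s^{s_2}\zeta_d(y+\tau v-x)\,d\tau .
\]
Then $g\ls d^{-1}$ and $|\nabla g|\ls d^{-2}$. The support of $g$ lies in a tube $\Sigma$ of radius $d$ and length $\ell\ls N|I|+d$. We test the identity
\[
\partial_s|\omega|+\dive(|\omega|u)=\rho|q|\,u\cdot\nabla r
\]
against $g$. The quantity to be estimated is then bounded by a multiple of
\[
d^{-1}\int_\Sigma|\omega(s_1)|+d^{-2}|I|\sup_I\|\omega\|_{L^2(\Sigma)}+d^{-1}|I| .
\]
If $d\le1$, Lemma~\ref{lem:tube} bounds this by $(1\wedge Nd^3)^{1/2}+d^{1/7}$. If $d>1$, it is $\ls1+|I|\ls N^{1/21}$. Both bounds are $\ls(N^{1/3}d)^{1/7}$.
\end{proof}

\section{Pointwise Estimates}\label{sec:point}
No constant in this section depends on $t_0$ or $x_0$.

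\begin{proposition}\label{prop}
Let a regular solution satisfy \eqref{H} on $[0,t_0]$, and assume $\|\nabla^2\psi(0)\|_2\ls1$. For each $x_0\in\R^3$ there is a sequence $(\mu_N)_{N\ge2}$ with $\sum\mu_N^2\ls1$ and
\[
|\psi_N(t_0,x_0)|\ls\mu_N\|\nabla\psi_N(t_0)\|_2+N^{-\delta/2}.
\]
\end{proposition}

We may assume that $N$ is large. The system is invariant under $(t,u,\psi)\mapsto(t_0-t,-u,\bar\psi)$. We apply this symmetry, call the new time $s$, and translate $x_0$ to the origin. From now on we estimate $\psi_N(0,0)$, and we know that $\|\nabla^2\psi(t_0)\|_2\ls1$. The letter $r$ still denotes the distance to the symmetry axis. Set
\begin{gather*}
\lambda_*=N^{1/3},\qquad s_*=\lambda_*^{-2},\qquad s_0=N^{-3/2-\delta},\qquad T=N^\delta\wedge t_0,\qquad \beta=10^{-4},\\
\Omega_s=\{Ns/16\le|x|\le16Ns\},\qquad \mu_N^2=N^{-\beta}+\int\big[|x|/\lambda_*\big]^{-\beta}\jb r^2|q(0,x)|\,dx .
\end{gather*}
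Then $\sum_N\mu_N^2\ls1$ by \eqref{H}.

\subsection{The Equation at Frequency $N$}
Let
\[
\varphi=-\nu\phi_{\le1},\qquad \cL_1=\cL-\varphi-c,\qquad Z=\psi_N-c\,\psi_{\le1}^2\,\Delta^{-1}\bar\psi_N .
\]
Note that $\|\psi_N\|_2\ls N^{-1}$ and $\|Z-\psi_N\|_2\ls N^{-3}$.

\begin{lemma}\label{lem:Z}
We have $\cL_1Z=O_{L^{6/5}}(N^{-2/3})+O_{L^2}(N^{-2})$.
\end{lemma}

\begin{proof}
Put $V_1=\Pi+\frac12|A|^2-\nu\phi_{>1}$. Then
\[
(\cL-\varphi)\psi_N=-i[P_N,A]\cdot\nabla\psi+[P_N,\varphi]\psi+P_N(V_1\psi)+P_N(f(\rho)\psi).
\]
Since $A$ is bounded in $H^1\cap L^\infty$, we have $\|A(\cdot-y)-A\|_3\ls|y|^{2/3}$. So the first term is $O_{L^{6/5}}(N^{-2/3})$. The second equals $[P_N,\varphi]\widetilde P_N\psi=O_{L^2}(N^{-2})$. By Lemma~\ref{lem:pot} and $\|\nabla|A|^2\|_{6/5}\ls1$,
\[
P_{\ge N/8}V_1=O_{L^{6/5}}(N^{-2/3})+O_{L^2}(N^{-3}),\qquad \|P_{<N/8}V_1\|_3\ls N^{1/6}.
\]
The low-frequency part multiplies only $\psi_{\ge N/8}=O_{L^2}(N^{-1})$, so the third term is acceptable.

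For the last term we use that the kernel of $P_N$ has mean zero, and expand $f(|\psi|^2)\psi$ to first order. Since $\||\psi(\cdot-y)-\psi|^2\|_{6/5}\ls|y|^{5/3}$,
\[
P_N(f(\rho)\psi)=(f+\rho f')\psi_N+f'\psi^2\bar\psi_N+O_{L^{6/5}}(N^{-5/3}).
\]
Put $g=c\psi_{\le1}^2$. The functions $\rho-1$ and $\psi_{>1}$ are bounded in $L^3$, so this equals $c\psi_N+g\bar\psi_N+O_{L^{6/5}}(N^{-1})$.

Finally, \eqref{sch} shows that $(i\partial_s+\frac12\Delta)\psi_N=O_{L^2}(1)$ and that $g,\nabla g,\Delta g,\partial_sg$ are bounded. Thus $(i\partial_s+\frac12\Delta)\bar\psi_N=\Delta\bar\psi_N+O_{L^2}(1)$, and $\cL_1(g\Delta^{-1}\bar\psi_N)=g\bar\psi_N+O_{L^2}(N^{-2})$.
\end{proof}

\subsection{Localized Bounds}
We measure the distance to the critical scales by
\[
E(\lambda,s)=[\lambda/\lambda_*]\,[\lambda s^{1/2}],\qquad\text{so that}\qquad [s/s_*]\le E(\lambda,s)^2 .
\]

\begin{lemma}\label{lem:loc}
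Let $0<s\le T$. For $j=1,2$,
\begin{equation}\label{shell}
\int_{\Omega_s}\big(\Phi_\lambda*|\omega(s)|\big)^j\ls\mu_N^2E(\lambda,s)^{1/800}.
\end{equation}
If in addition $s\le s_*N^{1/100}$, then
\begin{equation}\label{locZ}
N\|Z(s)\|_{L^2(\Omega_s)}\ls\|\nabla\psi_N(0)\|_2+N^{-1/20}.
\end{equation}
\end{lemma}

\begin{proof}
If $E\ge N^{1/12}$, the right side of \eqref{shell} is at least $1$, and the bound follows from \eqref{H}. Otherwise put $\ell=Ns$. Then
\[
s\le N^{-1/2},\qquad \ell\ge1,\qquad \lambda\ell\ge N^{1/2},\qquad [\ell/\lambda_*]\le E^2 .
\]
Let $\chi\ge0$ be a smooth annular cutoff equal to $1$ on $\{1/32\le|x|\le32\}$. Up to an error $O(N^{-1})$ from the tail of $\Phi_\lambda$, the left side of \eqref{shell} is controlled by $m(s)$, where
\[
m(\tau)=\int\chi(x/\ell)\jb r^2(\rho|q|)(\tau,x)\,dx .
\]
We have $m(0)\ls\mu_N^2E^{2\beta}$. By the transport equation and \eqref{ball},
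\[
|m'|\ls\int\jb r|q||u|+\ell^{-1}\int_{|x|\ls\ell}r^2|q||u|\ls\|\jb rq\|_2\|u\|_2\ls1 .
\]
This proves \eqref{shell}.

For \eqref{locZ} we may replace $Z$ by $\psi_N$. By \eqref{ball},
\[
\int_{\Omega_s\cap\{r\ge N^{1/2}\}}|\psi_N|^2\ls N^{1/2}s\,\|\psi_N\|_2^2\ls N^{-2-1/10}.
\]
For the remaining region let $\chi_1=(1+r^2/N)^{-1/2}$. It suffices to prove $\|\cL(\chi_1\psi_N)\|_2\ls N^{-2/5}$. Indeed, $A$ is real and divergence free, so this gives $\|\chi_1\psi_N(s)\|_2\le\|\psi_N(0)\|_2+CsN^{-2/5}$.

We have $[\cL,\chi_1]\psi_N=O_{L^2}(N^{-1/2})$ and $\cL\psi_N=-i[P_N,A]\cdot\nabla\psi+P_N(V\psi)$. For $\lambda\ge1$, Lemma~\ref{lem:pot} gives $|\nabla^jA_\lambda|\ls\lambda^{j-1}\jb r$. Hence $|A(x-y)-A(x)|\ls\jb{r(x)}|y|^{9/10}$. Since $\chi_1\jb r\ls N^{1/2}$, the commutator contributes $N^{1/2-9/10}$. The function $(V-\Pi)\psi$ has gradient $O_{L^2}(1)$ and contributes $N^{-1}$. The term $\Pi\psi$ contributes $N^{-1/2}$, because Lemma~\ref{lem:pot} gives
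\[
\|\chi_1\Pi_{\ge N/8}\|_2\ls N^{-1/2},\qquad \|\chi_1\Pi_{<N/8}\|_\infty\ls N^{1/4}\log N .\qedhere
\]
\end{proof}

\subsection{The Phase}
For $s_0\le s\le T$ put
\[
v=x/s,\qquad \cT=\partial_s+v\cdot\nabla-\tfrac i2\Delta,\qquad \cC_s(h)=N^{-1}s^{-1/2}\|h\|_{L^2(\Omega_s)} .
\]
Here $\partial_s+v\cdot\nabla$ is the time derivative at fixed $v$. Write $D=[\lambda/\lambda_*]$ and $s_\lambda=\lambda^{-2}D^{1/200}$. We define $\Theta=\Theta^0+\sum_\lambda\Theta_\lambda$ by
\begin{align*}
\Theta^0&=-\int_{s_0}^s\big(c+\varphi(\tau,\tau v)\big)\,d\tau,\\
\Theta_\lambda&=-\int_{s_0}^se^{-\lambda^2\tau(1-\tau/s)}\,v\cdot A_\lambda(\tau,\tau v)\,d\tau&&\text{if }\lambda\le\lambda_*,\\
\Theta_\lambda&=-\int_{s_0}^s1_{\tau\le s_\lambda}\,v\cdot\big(e^{\frac i2\tau(1-\tau/s)\Delta}A_\lambda(\tau)\big)(\tau v)\,d\tau&&\text{if }\lambda>\lambda_* .
\end{align*}
The sum converges at low frequencies by Lemma~\ref{lem:pot}. Its terms vanish for large $\lambda$.

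\begin{lemma}\label{lem:phase}
On $\Omega_s$ we have $|\im\Theta|\ls1$. Moreover,
\begin{gather}
\cC_s(\cT\Theta+v\cdot A+\varphi+c)+\cC_s(|\nabla\Theta|^2+|A|^2)\ls\mu_N[s/s_*]^{-\beta}+N^{-1/5},\label{cost}\\
\|\nabla\Theta(T)\|_{L^2(\Omega_T)}\ls N^{7/9}.\label{gradT}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1: pointwise bounds.} Let $k_\lambda=e^{-\lambda^2\tau(1-\tau/s)}$ if $\lambda\le\lambda_*$, and $k_\lambda=D^{1/40}1_{\tau\le s_\lambda}$ if $\lambda>\lambda_*$. For dyadic $S<2s$ define
\[
h_{\lambda,S}(s,x)=\frac N\lambda\int_{(S/2,S]\cap[s_0,s]}k_\lambda\,(\Phi_\lambda*|\omega|)(\tau,\tau v)\,d\tau .
\]
For $|\tau'|\le s_\lambda$, five integrations by parts in the convolution kernel give
\[
|\nabla^je^{i\tau'\Delta/2}A_\lambda|\ls D^{1/40}\lambda^{j-1}\Phi_\lambda*|\omega| .
\]
For any divergence-free field $A'$ we have $\Delta_x(v\cdot A'(\tau v))=(\tau/s)^2\,v\cdot(\Delta A')(\tau v)$. Also $\partial_s(\tau(1-\tau/s))=(\tau/s)^2$. Therefore, on $\Omega_s$,
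\begin{align}
|\cT\Theta_\lambda+v\cdot A_\lambda|&\ls\sum_S\lambda^2(S/s)^2h_{\lambda,S},&\im\Theta_\lambda&=0&&(\lambda\le\lambda_*),\label{low}\\
\cT\Theta_\lambda+v\cdot A_\lambda&=1_{s>s_\lambda}\,v\cdot A_\lambda,&|\Theta_\lambda|&\ls\sum_Sh_{\lambda,S}&&(\lambda>\lambda_*).\label{high}
\end{align}
Minkowski's inequality gives $\cT\Theta^0+\varphi+c=-\frac i2\Delta\Theta^0=O_{L^2}(s)$ and $\nabla\Theta^0=O_{L^4}(s)$. In $\nabla\Theta_\lambda$, the term in which the derivative falls on the explicit factor $v$ has $L^4$ norm
\[
\ls\frac1s\int_0^s(s/\tau)^{3/4}\lambda^{3/4}\|A_\lambda(\tau)\|_2\,d\tau\ls\lambda^{3/4}\wedge\lambda^{-1/4}.
\]
Consequently
\begin{equation}\label{grad}
|\nabla\Theta|\ls\sum_{\lambda,S}\lambda(S/s)h_{\lambda,S}+O_{L^4}(N^\delta)\qquad\text{on }\Omega_s .
\end{equation}

We now apply Lemma~\ref{lem:ray} on intervals of length at most $\lambda^{-2}$. For $\lambda\le\lambda_*$ we sum over them using $k_\lambda\le\exp(-\frac12\lambda^2(\tau\wedge(s-\tau)))$. For $\lambda>\lambda_*$ there are $O(D^{1/200})$ intervals. The result is
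\begin{equation}\label{hsup}
\sum_Sh_{\lambda,S}\ls\begin{cases}D^{1/7},&\lambda\le\lambda_*,\\ D^{3/100-1/7},&\lambda>\lambda_*.\end{cases}
\end{equation}
With \eqref{low} and \eqref{high}, this proves $|\im\Theta|\ls1$.

\textbf{Step 2: integral bounds.} Write $\kappa=\lambda S^{1/2}$, $E=E(\lambda,S)=D[\kappa]$, and $\mu=1\wedge\mu_NE^{1/1600}$. The map $x\mapsto\tau x/s$ sends $\Omega_s$ onto $\Omega_\tau$. So \eqref{H} and \eqref{shell} give
\begin{equation}\label{hLj}
\|h_{\lambda,S}\|_{L^j(\Omega_s)}\ls\frac N\lambda\Big(\frac sS\Big)^{3/j}\mu^{2/j}\int_{S/2}^{S\wedge s}k_\lambda\,d\tau,\qquad j=1,2 .
\end{equation}
We claim that
\begin{equation}\label{hcost}
\cC_s\big(\lambda^2(S/s)^2h_{\lambda,S}\big)\ls\frac Ss\,\mu\,c_{\lambda,S},\qquad c_{\lambda,S}=\begin{cases}D^{-5/7}[\kappa]^{-1/2},&\lambda\le\lambda_*,\\ D^{3/100}[\kappa]^{-1},&\lambda>\lambda_*.\end{cases}
\end{equation}
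If $\lambda\le\lambda_*$, the integral in \eqref{hLj} is $\ls\lambda^{-2}(1\wedge\kappa^2)$. The case $j=2$ bounds the left side of \eqref{hcost} by $(S/s)\mu[\kappa]^{-1}$. Interpolation of the case $j=1$ with \eqref{hsup} bounds it by
\[
\frac Ss\,\mu\,D^{1/14}\Big(\frac{\lambda^3}N\Big)^{1/2}\frac{1\wedge\kappa}\kappa\le\frac Ss\,\mu\,D^{-10/7}.
\]
The geometric mean of these two bounds is \eqref{hcost}. If $\lambda>\lambda_*$, the case $j=2$ gives $(S/s)\mu D^{1/40}\kappa$. This suffices, because $h_{\lambda,S}=0$ unless $\kappa^2\le2D^{1/200}$.

\textbf{Step 3: summation.} By \eqref{hsup} and \eqref{hcost},
\[
\cC_s\big(\lambda^2(S/s)^2h_{\lambda,S}^2\big)+1_{\lambda\le\lambda_*}\cC_s\big(\lambda^2(S/s)^2h_{\lambda,S}\big)\ls\frac Ss\mu_NE^{-1/1600}\ls\mu_N[s/s_*]^{-\beta}E^{-1/3200}.
\]
Every negative power of $E$ is summable over $(\lambda,S)$. This controls the sum of the terms \eqref{low}. By \eqref{grad} and the triangle inequality in $L^4$, it also controls the main part of $\cC_s(|\nabla\Theta|^2)$.

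For the terms \eqref{high}, the condition $s>s_\lambda$ means $\lambda s^{1/2}>D^{1/400}$. Thus \eqref{shell} gives
\[
\cC_s(v\cdot A_\lambda)\ls(\lambda s^{1/2})^{-1}\mu_NE(\lambda,s)^{1/1600}\le\mu_NE(\lambda,s)^{-1/1600},
\]
which is summed in the same way. All remaining terms in \eqref{cost} are $O_{L^2}(N^{2\delta})$. They contribute at most $N^{2\delta-1}s_0^{-1/2}\le N^{-1/5}$. This proves \eqref{cost}.

Finally, \eqref{grad}, \eqref{hcost} and $\mu\le1$ give
\[
\|\nabla\Theta(T)\|_{L^2(\Omega_T)}\ls NT^{1/2}\sum_{\lambda,S}\lambda^{-1}c_{\lambda,S}+N^\delta(NT)^{3/4}.
\]
For $\lambda\le\lambda_*$ we have $\lambda^{-1}c_{\lambda,S}=\lambda_*^{-5/7}S^{1/7}\kappa^{-2/7}[\kappa]^{-1/2}$, with sum $\ls N^{-5/21}T^{1/7}$. The terms with $\lambda>\lambda_*$ sum to $O(\lambda_*^{-1})$. This proves \eqref{gradT}.
\end{proof}

\subsection{The Remote Past}\label{sec:far}
Let $J=x+is\nabla$. This operator commutes with $i\partial_s+\frac12\Delta$.

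\begin{lemma}\label{lem:far}
Suppose that $T=N^\delta$, and that at time $s=T$
\begin{equation}\label{class}
\|\Gamma\|_\infty\ls T^{-3/2},\qquad \|\Gamma\|_2\ls N^{3/2},\qquad \|J\Gamma\|_2\ls N^{7/9}.
\end{equation}
Then $|\jb{\psi_N(T),\Gamma}|\ls T^{-1/2}$.
\end{lemma}

\begin{proof}
Let $n=\rho-1$ and $\Lambda=(\nu-c\Delta+\frac14\Delta^2)^{1/2}$. We have $\rho\nabla K=\frac14\nabla\Delta\rho-\dive(\nabla\sqrt\rho\otimes\nabla\sqrt\rho)$. Hence $U=\Lambda n+i\partial_sn$ solves $i\partial_sU=\Lambda U-\mathcal N$, where
\[
\mathcal N=\partial_j\partial_k\big(\rho u_ju_k+\partial_j\sqrt\rho\,\partial_k\sqrt\rho\big)+\Delta\big(p(\rho)-p(1)-cn\big)-\nu\dive(n\nabla\phi).
\]
By \eqref{H}, $\mathcal N$ is a sum of first and second derivatives of functions bounded in $L^1$. The operator $\Lambda+\frac12\Delta$ is bounded on $L^2$, and $\frac12\nabla\rho+i\rho u=\bar\psi\nabla\psi+i\rho A$. Therefore
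\[
U=-\dive(\bar\psi\nabla\psi)+O_{L^2}(1).
\]
In particular $\|\widetilde P_NU\|_2\ls N$ at all times, and $\|U(t_0)\|_2\ls1$.

At time $T$ put $\Gamma_1=N^2(-\Delta)^{-1}P_N\Gamma$ and $\Gamma_2=\bar\psi_{\le1}\Gamma_1$. Both satisfy \eqref{class}. Indeed, the commutator of $J$ with the first multiplier has $L^2$ operator norm $O(N^{-1})$, and $[J,\bar\psi_{\le1}]=iT\nabla\bar\psi_{\le1}$. Since $\bar\psi\psi_{\le1}=1+O_{L^2}(1)$ and $\|\nabla\Gamma_1\|_\infty\ls N$,
\[
\jb{U,\Gamma_2}=\jb{\nabla\psi,\nabla\Gamma_1}+O(N^{3/2})=N^2\jb{\psi_N,\Gamma}+O(N^{3/2}).
\]

Write $\Gamma_2=e^{iT\Delta/2}g$, so that $\|xg\|_2\ls N^{7/9}$. Take $\zeta\in C_c^\infty$ equal to $1$ on the unit ball, and $\widetilde P_N$ with $\widetilde P_N\Gamma_2=\Gamma_2$. For $s\ge T$ set
\[
\Gamma_3(s)=\widetilde P_Ne^{-i(s-T)\Lambda}e^{iT\Delta/2}(\zeta g).
\]
Then $|\jb{U(T),\Gamma_2-\Gamma_3(T)}|\ls N^{1+7/9}$.

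The explicit formula for $e^{iT\Delta/2}$ and the bound $\|\Gamma_2\|_\infty\ls T^{-3/2}$ show that $e^{i|x|^2/2T}g$ has a bounded Fourier transform. As $T\ge1$, it follows that $\widehat{\zeta g}$ and all its derivatives are $O(1)$. On $|\xi|\simeq N$, the phase $x\cdot\xi-T|\xi|^2/2-(s-T)\Lambda(\xi)$ has gradient $x-s\xi+O(s)$, Hessian $-s(I+O(N^{-4}))$, and higher derivatives $O(s)$. We cut the frequency integral into unit cubes. Stationary phase gives $O(s^{-3/2})$ for the $O(1)$ cubes near $x/s$. Integration by parts gives $O((sd)^{-4})$ for a cube at large distance $d$ from $x/s$. Thus
\[
\|\nabla^j\Gamma_3(s)\|_\infty\ls N^js^{-3/2},\qquad j=1,2 .
\]
By Duhamel's formula,
\[
|\jb{U(T),\Gamma_3(T)}|\ls\|U(t_0)\|_2N^{3/2}+N^2\int_T^{t_0}s^{-3/2}\,ds\ls N^{3/2}+N^2T^{-1/2}.
\]
Division by $N^2$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop}}
Let $k$ be the convolution kernel of a real radial multiplier $\chi_0(\xi/N)$, where $\chi_0=1$ on $\{1/2\le|\xi|\le2\}$ and $\chi_0$ is supported in $\{1/4\le|\xi|\le4\}$. Put $\Gamma_0=e^{is\Delta/2}k$. Then $\psi_N(0,0)=\jb{\psi_N(0),\Gamma_0(0)}$, and
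\[
|\Gamma_0|+N|J\Gamma_0|\ls N^3\wedge s^{-3/2},\qquad \|\Gamma_0\|_2+N\|J\Gamma_0\|_2\ls N^{3/2}.
\]
Take a cutoff $\chi$ equal to $1$ on $\{1/8\le|x|\le8\}$ and supported in $\{1/16\le|x|\le16\}$. For $0\le s\le T$ define
\[
\Gamma=\Gamma_0\quad(s<s_0),\qquad \Gamma=\chi\big(x/(Ns)\big)e^{i\Theta}\Gamma_0\quad(s\ge s_0).
\]
By Lemma~\ref{lem:phase}, $|\Gamma|\ls|\Gamma_0|$. Where $\chi\ne1$, nonstationary phase gives $|\Gamma_0|+|\nabla\Gamma_0|\ls_jN^4(N^2s+N|x|)^{-j}$ for every $j$. Since $N^2s_0=N^{1/2-\delta}$, the jump of $\Gamma$ at $s_0$ and all terms with derivatives of $\chi$ contribute $O(N^{-10})$. We obtain
\begin{equation}\label{pair}
|\psi_N(0,0)|\ls|\jb{\psi_N(T),\Gamma(T)}|+\int_0^T\big(|\jb{\cL_1Z,\Gamma}|+|\jb{Z,\cL_1\Gamma}|\big)\,ds+N^{-3/2}.
\end{equation}

If $T=t_0$, the first term is $\ls N^{-2}N^{3/2}$. Otherwise \eqref{gradT} shows that $\Gamma(T)$ satisfies \eqref{class}, and the first term is $\ls N^{-\delta/2}$.

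We have $\|\Gamma\|_6\ls N^{1/2}(N^2\wedge s^{-1})$. So Lemma~\ref{lem:Z} gives
\[
\int_0^T|\jb{\cL_1Z,\Gamma}|\,ds\ls N^{-1/6}\log N+N^{\delta-1/2}.
\]

For $s<s_0$ we have $\cL_1\Gamma=O_{L^2}(N^{5/2})$, which contributes $N^{3/2}s_0=N^{-\delta}$. For $s\ge s_0$ we use $i\nabla\Gamma_0=s^{-1}J\Gamma_0-v\Gamma_0$ and find
\[
e^{-i\Theta}\cL_1(e^{i\Theta}\Gamma_0)=-\Big(\cT\Theta+v\cdot A+\varphi+c+\tfrac12\nabla\Theta\cdot\nabla\Theta+A\cdot\nabla\Theta\Big)\Gamma_0+\frac{\nabla\Theta+A}s\cdot J\Gamma_0 .
\]
The bracket is controlled by \eqref{cost}. The last term is at most a multiple of $s^{-3/2}(|\nabla\Theta|+|A|)/(Ns)$. By H\"older's inequality,
\[
\cC_s\Big(\frac{|\nabla\Theta|+|A|}{Ns}\Big)^2\ls\frac{N^{-3/2}}s\,\cC_s(|\nabla\Theta|^2+|A|^2)\ls N^{-2\delta}.
\]
Indeed, the middle expression is $\ls N^{\delta-\beta/3}$ for $s_0\le s\le1/N$, and $\ls N^{-1/2}$ for $s\ge1/N$. It follows that the times $s\ge s_0$ contribute at most a multiple of
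\[
\int_{s_0}^TN\|Z(s)\|_{L^2(\Omega_s)}\big(\mu_N[s/s_*]^{-\beta}+N^{-\delta}\big)\frac{ds}s .
\]
We use \eqref{locZ} for $s\le s_*N^{1/100}$, and $N\|Z\|_2\ls1$ for larger $s$. The integral is then $\ls\mu_N\|\nabla\psi_N(0)\|_2+N^{-\delta}\log N$. Inserting these bounds in \eqref{pair} proves the proposition. \qed

\subsection{Proof of Theorem~\ref{thm1}}
We return to the original time and coordinates. Fix $\eta_0\in(0,1/2)$ such that $p'>0$ on $[1-\eta_0,1+\eta_0]$. Initially $\|\rho_0-1\|_\infty\ls\eps^{1/2}$ and $\|\nabla^2\psi(0)\|_2\ls1$.

Suppose that $\|\rho-1\|_\infty\le\eta_0$ on $[0,t_0]$. Then $F(\rho)\simeq(\rho-1)^2$, and energy conservation gives
\[
\|\rho-1\|_{H^1}+\|u\|_2+\nu\|\nabla\phi\|_2+\|\nabla\psi\|_2\ls\eps .
\]
Since $q$ has one sign, \eqref{impulse} gives $\int r^2|q|\ls1$. Thus \eqref{H} holds with a constant independent of $t_0$.

The function $|\psi_{\le1}|^2-1$ is $O_{L^2}(\eps)$ and has bounded frequency, so it is $O_{L^\infty}(\eps)$. We apply Bernstein's inequality for $2\le N\le1/\eps$. For larger $N$ we apply Proposition~\ref{prop} and the Cauchy--Schwarz inequality. This gives
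\[
\|\rho(t_0)-1\|_\infty\ls\eps+\sum_{2\le N\le1/\eps}\eps N^{1/2}+\|\nabla\psi(t_0)\|_2+\sum_{N>1/\eps}N^{-\delta/2}\ls\eps^{\delta/2}.
\]
For small $\bar\eps$ this is less than $\eta_0/2$. By continuity, these bounds hold on the whole interval of existence. By Theorem~\ref{thm2}, that interval is $[0,\infty)$. \qed

\section{Propagation of Regularity}\label{sec:reg}
We prove Theorem~\ref{thm2}. Constants may now depend on $T_*$, on the data, and on the bounds for $\rho^{\pm1}$. We extend the solution to $[-t_1,T_*)$ for some $t_1>0$.

We have $|F(\rho)|\ls(\rho-1)^2$ and $\frac d{dt}\|\rho-1\|_2^2=2\int\rho u\cdot\nabla\rho$. Energy conservation and Gronwall's lemma therefore bound $\|\rho-1\|_{H^1}+\|u\|_2+\nu\|\nabla\phi\|_2$. Also $\frac d{dt}\int\jb x^2\rho|q|\ls\|\jb xq\|_2\|u\|_2$. Hence $\|\jb x^2q\|_1\ls1$, and \eqref{H} holds.

For large $|x|$, split the Biot--Savart integral at $|x-y|=d$ and at $|x-y|=|x|/2$. Using $\Phi_\lambda*|\omega|\ls\lambda^{2/3}$, we get $|A(x)|\ls d^{1/3}+d^{-2}|x|^{-1}+|x|^{-2}$. The choice $d=|x|^{-3/7}$ gives
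\begin{equation}\label{decay}
|A|\ls\jb x^{-1/7}.
\end{equation}

\subsection{A Smoothing Estimate}
Let $a=41/20$ and $b=82$, so that $1/a+1/b=1/2$. Put $\varpi=\jb x^{3-a}/r$, and define
\[
\|g\|_{\cW}=\|\varpi^{1/a}g\|_a,\qquad \|g\|_{\cS}=\|\varpi^{-1/a}g\|_b,\qquad \|g\|_{\cS'}=\|\varpi^{1/a}g\|_{b'} .
\]
H\"older's inequality gives
\begin{equation}\label{holder}
\|gh\|_2\le\|g\|_{\cW}\|h\|_{\cS},\qquad \|gh\|_{\cS'}\le\|g\|_{\cW}\|h\|_2 .
\end{equation}
The functions $1/r$ and $\jb x/r$ are $A_1$ weights, and hence so is $\varpi$. Thus $\bM$ and the Calder\'on--Zygmund operators are bounded on $\cW$, $\cS$, $\cS'$ and $L^{a/2}(\varpi)$; see \cite[Chapter V]{Stein}. The bounds for $q$ show that $r|q|^{1/2}$ and $r^{1/2}q$ are bounded in $\cW$. With Lemma~\ref{lem:pot}, we conclude that
\begin{equation}\label{Wb}
\|\omega\|_{\cW}+\|\nabla A\|_{\cW}+\|\omega\|_{\cS'}+\sup_\lambda\|\Pi_\lambda\|_{\cW}\ls1 .
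\end{equation}

The next lemma combines local smoothing with Strichartz estimates on short intervals, in the manner of Staffilani and Tataru \cite{ST}.

\begin{lemma}\label{lem:smooth}
Let $N$ be large. Let $w$ be axisymmetric with frequency $\simeq N$, and let $\cL w=G_1+G_2$ on $[0,t]$, where $t<T_*$. Then
\[
\|w\|_{L^\infty L^2}+N^{1/b}\|w\|_{L^2\cS}\ls\|w(0)\|_2+\|G_1\|_{L^1L^2}+N^{-1/b}\|G_2\|_{L^2\cS'} .
\]
\end{lemma}

\begin{proof}
Call the left side $\mathsf X$ and the right side $\mathsf Y$. By \eqref{bern}, $\mathsf X$ is finite. Put $\mathsf Z^2=\mathsf Y^2+\mathsf X\mathsf Y+N^{-1/b}\mathsf X^2$. It suffices to show that $\mathsf X\ls\mathsf Z$. The $L^2$ identity gives $\|w\|_{L^\infty L^2}\ls\mathsf Z$.

For dyadic $\ell\ge1$ let $m=(\ell^2+|x|^2)^{1/2}$, and differentiate $\int\nabla m\cdot\im(\bar w\nabla w)$ in time. Since $\nabla^2m\ge\ell^2m^{-3}I$, we obtain
\[
\frac1\ell\int_0^t\!\!\int_{|x|\le4\ell}|\nabla w|^2\ls N\|w\|_{L^\infty L^2}^2+\int_0^t\!\!\int\big(|\nabla A||w|+|G_1|+|G_2|\big)\big(|\nabla w|+|w|\big)\ls N\mathsf Z^2 .
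\]
The last step uses \eqref{holder}, \eqref{Wb} and $|\nabla w|\ls N\bM w$. Since $|w|\ls N^{-1}\Phi_N*|\nabla w|$, it follows that
\begin{equation}\label{kato}
\big\||w|+N^{-1}|\nabla w|\big\|_{L^2([0,t]\times B(0,2\ell))}\ls(\ell/N)^{1/2}\mathsf Z .
\end{equation}

On axisymmetric functions, the kernel of $e^{it\Delta/2}$ with respect to $r'dr'dx_3'$ has modulus $C|t|^{-3/2}|J_0(rr'/t)|\ls|t|^{-1}(rr')^{-1/2}$, where $J_0$ is the Bessel function. So $r^{1/2}e^{it\Delta/2}r^{-1/2}$ is unitary on $L^2(dr\,dx_3)$ and maps $L^1$ to $L^\infty$ with norm $\ls|t|^{-1}$. The Strichartz estimates of \cite{KT} for this decay rate give the following. If $g$ is axisymmetric, $(i\partial_t+\frac12\Delta)g=H_1+H_2$ on $I$, and $t_I\in I$, then
\[
\|r^{1/a}g\|_{L^a_IL^b}\ls\|g(t_I)\|_2+\|H_1\|_{L^1_IL^2}+\|r^{-1/a}H_2\|_{L^{a'}_IL^{b'}} .
\]

We apply this to $g=\chi_\ell w$, where $(\chi_\ell)$ is a radial dyadic partition of unity with $\jb x\simeq\ell$ and $|x|\le2\ell$ on the support of $\chi_\ell$. By \eqref{decay}, the source is $\chi_\ell(G_1+G_2)$ plus a term bounded by $C\ell^{-1/7}(|\nabla w|+|w|)1_{|x|\le2\ell}$. Divide $[0,t]$ into intervals of length $\tau=\ell^{1/7}/N$, the first one possibly shorter. On the first interval take $t_I=0$. On the others choose $t_I$ with $\|g(t_I)\|_2\le\tau^{-1/2}\|g\|_{L^2_IL^2}$. H\"older's inequality in time, square summation over $I$, and \eqref{kato} give
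\[
\|r^{1/a}\chi_\ell w\|_{L^2L^b}\ls\tau^{1/b}\Big(\mathsf Y+\tau^{-1/2}(\ell/N)^{1/2}\mathsf Z+(\tau N)^{1/b}\mathsf Y\Big)\ls N^{-1/b}\ell^{3/7+1/574}\mathsf Z .
\]
The $\cS$ norm carries the additional factor $\ell^{-(3-a)/a}=\ell^{-19/41}$. Since $19/41>3/7+1/574$, we can sum over $\ell$.
\end{proof}

\subsection{Time Differences}
Let $\sigma=11/4$ and $\eta=10^{-3}$. Fix $t<T_*$, and define
\[
X=X(t)=1+\sup_{N\ge1}\ \sup_{-t_1\le t'\le t}N^\sigma\|\psi_N(t')\|_2,\qquad L=X^{1/(\sigma-1)} .
\]
All estimates below refer to times at most $t$. Recall that $\psi^{\pm1}$ are bounded. The composition estimate in Besov spaces \cite[Section 2.8]{BCD} gives
\[
\|P_{>\lambda}\mathcal F(\psi)\|_2\ls\lambda^{-\sigma}X\qquad(\lambda\ge1)
\]
for every $\mathcal F$ that is smooth on $\mathbb C\setminus\{0\}$. Put $R=(i\partial_t+\frac12\Delta)\psi=V\psi-iA\cdot\nabla\psi$. Bernstein's inequality and Lemma~\ref{lem:pot} give
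\begin{equation}\label{Rb}
\|\nabla\psi\|_\infty+\|u\|_\infty+\|\nabla R\|_2\ls X,\qquad R=O_{L^2}(1)+O_{L^\infty}(1).
\end{equation}
Next, $\|\nabla\psi_\lambda\|_2\ls1\wedge(L/\lambda)^{\sigma-1}$. With \eqref{bern}, this yields $\|\nabla^2\psi\|_2+\|r^{1/2}\nabla\psi\|_\infty\ls L$. Hence $|u\times\omega|\ls|\omega|+Lr^{1/2}|q|$. For $V_2=\Pi+\frac12|A|^2$ we deduce
\begin{equation}\label{V2}
\|A_t\|_{\cW}+\|\nabla V_2\|_{\cW}\ls L,\qquad \|\nabla V_2\|_{\cS'}+\|P_{\le1}V_2\|_\infty+\sup_{\lambda>1}\|P_\lambda V_2\|_{\cW}\ls1 .
\end{equation}

Given $N$, let $\sD g(t')=g(t')-g(t'-N^{-2})$ and $w=\sD^k\psi_N$, where $k=3/\eta$.

\begin{lemma}\label{lem:source}
Suppose that $N$ is large and $N\ge L^{1-\eta}$. Then $\cL w=G_1+G_2$ on $[0,t]$, with
\[
\|G_1(t')\|_2\ls N^{-\sigma}X(t'),\qquad \|G_2(t')\|_{\cS'}\ls N^{4\eta-\sigma}X(t).
\]
\end{lemma}

\begin{proof}
Choose a dyadic $M\simeq N^{1-\eta}$, and note that $L\le N^{1+2\eta}$. By \eqref{sch},
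\begin{align*}
\cL w={}&\sD^kP_N\big((f(\rho)-\nu\phi+P_{\le1}V_2)\psi\big)\\
&+\sD^kP_N\big((P_{>1}V_2)\psi_{>M}\big)-i\sD^k\big([P_N,A]\cdot\nabla\psi_{>M}\big)-i[\sD^k,A]\cdot\nabla\psi_N\\
&+\sD^kP_N\big((\widetilde P_NV_2)\psi_{\le M}-i(\widetilde P_NA)\cdot\nabla\psi_{\le M}\big).
\end{align*}
The first line is $G_1$. Its bound follows from the composition estimate and $\nu\|\phi_{>\lambda}\|_2\ls\lambda^{-3}$.

\textbf{Step 1: the second line.} We estimate its three terms in $\cS'$ by \eqref{holder}. By \eqref{V2}, the first is $\ls\sum_{\lambda>M}\log(\lambda N)\lambda^{-\sigma}X$. For the second we use
\[
|A(x)-A(x')|\ls|x-x'|\big(\bM\nabla A(x)+\bM\nabla A(x')\big)
\]
and obtain $N^{-1}M^{1-\sigma}X$. The third is $\ls N^{-2}L\,N^{1-\sigma}X$. All three are $\ls N^{4\eta-\sigma}X$.

\textbf{Step 2: slow factors.} We call $g$ \emph{slow of size $\alpha$} if it has frequency $\ls M$ and $\|\partial_t^jg\|_\infty\ls\alpha M^{2j}$ for $j\le k$. Put $\gamma=M\wedge X$. We claim that
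\begin{equation}\label{split}
\begin{aligned}
A&=\mathrm{slow}(1)+O_{L^2}(M^{-1}),&\psi_{\le M}&=\mathrm{slow}(1)+O_{L^2}(M^{-2}L)+O_{L^\infty}(M^{-2}),\\
\nabla\theta&=\mathrm{slow}(\gamma)+O_{L^2}(M^{1-\sigma}X),&\nabla\psi_{\le M}&=\mathrm{slow}(\gamma)+O_{L^2}(M^{1-\sigma}X).
\end{aligned}
\end{equation}
Let $\mathcal J$ be a smooth average over the preceding time interval of length $M^{-2}$. Then $\|g-\mathcal Jg\|\ls M^{-2}\sup\|\partial_tg\|$ in any norm. For $A$, $\psi_{\le M}$ and $\nabla\psi_{\le M}$ we take the slow parts $\mathcal JA_{\le M}$, $\mathcal J\psi_{\le M}$ and $\mathcal J\nabla\psi_{\le M}$. The errors are controlled by $\|A\|_{H^1}\ls1$ and
\[
\|\partial_tA_{\le M}\|_2\ls M,\qquad \partial_t\psi=O_{L^2}(L)+O_{L^\infty}(1),\qquad \|\partial_t\nabla\psi_{\le M}\|_2\ls M^{3-\sigma}X .
\]

For $\nabla\theta$ we take $\mathcal Jz$, where $z=\im\big(P_{\le M}(\psi^{-1})\nabla\psi_{\le M}\big)$. We have $\|z\|_\infty\ls\gamma$ and $\|\nabla\theta-z\|_2\ls M^{1-\sigma}X$. In particular $P_{>8M}\nabla\theta=O_{L^2}(M^{1-\sigma}X)$. It remains to check that $\|P_{\le8M}\nabla\theta_t\|_2\ls M^{3-\sigma}X$. Here $\theta_t=\re\big(\psi^{-1}(\frac12\Delta\psi-R)\big)$. By \eqref{Rb}, $\|\nabla(\psi^{-1}R)\|_2\ls X$. Also $\|\psi^{-1}\Delta\psi\|_2\ls X$, and for large $\lambda$
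\[
\|P_\lambda(\psi^{-1}\Delta\psi)\|_2\ls\|\Delta\psi_{\ge\lambda/8}\|_2+\lambda^2\|P_{\ge\lambda/8}(\psi^{-1})\|_2\ls\lambda^{2-\sigma}X .
\]
This proves \eqref{split}.

\textbf{Step 3: the third line.} Write $G=\cO(\alpha,\alpha')$ if
\[
\|\sD^jG\|_{\cS'}\ls\alpha N^{-j\eta}+\alpha'\qquad\text{for }0\le j\le k .
\]
By the discrete Leibniz rule, multiplication by a slow function multiplies $\alpha$ and $\alpha'$ by its size. Put $\varrho=M^{-2}+M^{-\sigma}X$, so that $\gamma\varrho\ls M^{1-\sigma}X$. We claim that, for each fixed $C$,
\begin{equation}\label{slowvort}
P_{\le CN}\omega=\cO(1,\varrho).
\end{equation}
We use induction on $j$, for all $C$ at once. The case $j=0$ is \eqref{Wb}. By \eqref{split}, $u=\mathrm{slow}(M)+O_{L^2}(M\varrho)$. In $P_{\le CN}(u\times\omega)$, the slow part meets only $P_{\le4CN}\omega$. Since $\omega_t=\curl(u\times\omega)$, the induction hypothesis and \eqref{holder} give
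\[
\|\sD^{j+1}P_{\le CN}\omega\|_{\cS'}\ls N^{-1}\sup\|\sD^jP_{\le CN}(u\times\omega)\|_{\cS'}\ls\frac MN\big(N^{-j\eta}+\varrho\big).
\]
This proves \eqref{slowvort}.

It follows that $\widetilde P_NA=\cO(N^{-1},N^{-1}\varrho)$. Also $\|\widetilde P_NA\|_{\cW}\ls N^{-1}$. So \eqref{split} gives
\[
(\widetilde P_NA)\cdot\nabla\psi_{\le M}=\cO(1,M^{-\sigma}X).
\]

Next we show that $\widetilde P_NV_2=\cO(1,M^{-\sigma}X)$. For $j=0$ this follows from \eqref{V2}. For $j\ge1$ we use $A\times\omega=\frac12\nabla|A|^2-A\cdot\nabla A$ to write
\[
V_2=-\Delta^{-1}\dive(\nabla\theta\times\omega)+\Delta^{-1}\dive\dive(A\otimes A).
\]
The first term is handled by \eqref{split} and \eqref{slowvort}, with a factor $N^{-1}$ from $\Delta^{-1}\dive$. For the second, write $A=A^\flat+A^\sharp$ with $A^\flat=\mathcal JA_{\le M}$. Then
\[
\widetilde P_N(A\otimes A)=\widetilde P_N\big(A^\flat\otimes A+A\otimes A^\flat+A^\sharp\otimes A^\sharp\big).
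\]
The first two products contribute $\cO(N^{-1},N^{-1}\varrho)$. For the last one,
\[
\|\sD(A^\sharp\otimes A^\sharp)\|_{\cS'}\ls\sup\|\sD A\|_{\cW}\,\sup\|A^\sharp\|_2\ls N^{-2}LM^{-1}\le M^{-\sigma}X ,
\]
and the same bound follows for all higher differences.

Thus the product of $\widetilde P_NV_2$ with the slow part of $\psi_{\le M}$ is $\cO(1,M^{-\sigma}X)$. By \eqref{V2} and \eqref{split}, its product with the rest of $\psi_{\le M}$ has $\cS'$ norm
\[
\ls M^{-2}N^{-1}L^2\le M^{-3}L^{3-\sigma}X\ls N^{4\eta-\sigma}X .
\]
Since $N^{-k\eta}=N^{-3}$, the third line satisfies the bound for $G_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
Put $h=N^{-2}$. Duhamel's formula on intervals of length at most $kh$ gives
\[
w=(1-e^{-ih\Delta/2})^k\psi_N+O\big(h\sup\|P_NR\|\big),
\]
both in $L^2$ and in $L^\infty$. The symbol $1-e^{ih|\xi|^2/2}$ does not vanish for $N/2\le|\xi|\le2N$. Therefore
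\begin{equation}\label{recover}
\|\psi_N\|_2\ls\|w\|_2+N^{-3}X,\qquad |\nabla^2\psi_N|\ls N^2\,\Phi_N*|w|+\sup\|P_NR\|_\infty .
\end{equation}

Let $N_1$ be large. For $N\ge\max\{N_1,L^{1-\eta}\}$ we apply Lemmas~\ref{lem:smooth} and~\ref{lem:source}, together with \eqref{recover}. For smaller $N$ we use $\|\psi_N\|_2\ls N^{-1}$. With a constant independent of $N_1$ and $t$, we obtain
\[
X(t)\ls N_1^{\sigma-1}+X(t)^{1-\eta}+N_1^{4\eta-1/b}X(t)+\int_0^tX(t')\,dt' .
\]
Since $4\eta<1/b$, we can fix $N_1$ so that the third term is absorbed. Young's inequality and Gronwall's lemma then show that $X$ is bounded on $[0,T_*)$. Lemma~\ref{lem:smooth} now gives $\|w\|_{L^2\cS}\ls N^{-\sigma-1/b}$ for all large $N$.

In particular $u$ is bounded. So a fixed ball $B$ contains the unit neighborhood of the support of $q$, and $\omega$ is bounded. The functions $\nabla\psi$, $A$ and $V$, and hence $R$, are bounded in $C^{1/4}$. For $x\in B$ we have $\|\Phi_N(x-\cdot)\|_{\cS'}\ls N^{3/b+1/a}$. By \eqref{recover},
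\[
\|\nabla^2\psi_N\|_{L^2([0,T_*);L^\infty(B))}\ls N^{5/2+1/b-\sigma}+N^{-1/4}.
\]
This is summable in $N$. Hence $\nabla^2\theta\in L^1([0,T_*);L^\infty(B))$.

Finally, the logarithmic estimate for the Biot--Savart law gives $\|\nabla A\|_\infty\ls\log(2+\|\nabla q\|_\infty)$. The transport equation for $q$ then yields
\[
\frac d{dt}\log(2+\|\nabla q\|_\infty)\ls\|\nabla^2\theta\|_{L^\infty(B)}+\log(2+\|\nabla q\|_\infty).
\]
Thus $\nabla q$ and $\nabla A$ are bounded, and $\nabla u\in L^1([0,T_*);L^\infty(B))$. By \eqref{tame}, all the norms $\mathcal E_k$ stay bounded. The local theory of Section~\ref{sec:local} continues the solution beyond $T_*$. \qed

\end{document}
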